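\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}

\begin{document}
\title{On the exact convergence rate of the sum-of-squares hierarchy on algebraic manifolds with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
This paper determines the worst-case convergence rate of Lasserre's sum-of-squares hierarchy for regular polynomial optimization problems. We prove that the error at level $r$ is $O(r^{-4})$ if the constraints are Archimedean and the linear independence constraint qualification holds at the global minimizers. The constraint qualification can be replaced by variational sufficiency or by the second-order sufficient condition. The proof establishes the rate for smooth nonnegative functions on a box and carries it to the feasible set through tangent-space local models. The same models give a matching lower bound. Hence the worst-case error is $\Theta(r^{-4})$ on spheres, Stiefel manifolds, balls and simplices of dimension at least four, and on hypercubes of dimension at least two. In particular, the $O(r^{-2})$ bound of Fang and Fawzi for the sphere is not tight. Without any regularity, we obtain the rate $O(r^{-2\alpha})$, where $\alpha$ is an error bound exponent of the constraints.
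\end{abstract}

\section{Introduction}
We study the polynomial optimization problem
\begin{equation}\label{eq:P}
\begin{array}{ll}
\min & f(x)\\
\text{s.t.} & g(x)\ge0,\quad x\in\M:=\{x\in\R^N\mid h(x)=0\},
\end{array}
\end{equation}
where $f:\R^N\to\R$, $g:\R^N\to\R^m$ and $h:\R^N\to\R^\ell$ are polynomial maps. Either group of constraints may be absent. The feasible set $S$ is assumed nonempty, and $f^*$ is the optimal value. Typical feasible sets are spheres, Stiefel manifolds, balls, simplices and hypercubes. The resulting problems include tensor norms, copositivity tests and optimization with orthogonality constraints.

The standard global method for \eqref{eq:P} is the sum-of-squares (SOS) hierarchy of Lasserre \cite{L01} and Parrilo \cite{P03}. Let $\Q_r$ be the cone of polynomials
\[
\sigma_0+\sum_{i=1}^m\sigma_ig_i+\sum_{j=1}^{\ell}q_jh_j,
\]
where the $\sigma_i$ are SOS, the $q_j$ are polynomials, and each summand has degree at most $2r$. Level $r$ of the hierarchy is the semidefinite program
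\[
f_r:=\sup\{\gamma\mid f-\gamma\in\Q_r\}\le f^*.
\]
Throughout, $\Q:=\bigcup_r\Q_r$ is assumed to be \emph{Archimedean}, that is, $\Lambda^2-\|x\|^2\in\Q$ for some $\Lambda$. Putinar's theorem \cite{P93} then gives $f_r\to f^*$. We ask how fast this convergence is, for a fixed problem, as $r\to\infty$.

For general sets, Nie and Schweighofer \cite{NS07} proved a logarithmic rate, and Baldi and Mourrain \cite{BM23} a polynomial one. Under the linear independence constraint qualification (LICQ), the bound of Baldi, Mourrain and Parusi\'nski \cite{BMP25} is $O(r^{-1/10})$. Tran and Toh \cite{TT25} obtained $O(r^{-\alpha})$, where $\alpha\le1$ is an error bound exponent, for the stronger Schm\"udgen-type hierarchy, which also uses products of the $g_i$. Convergence is finite if LICQ, strict complementarity and the second-order sufficient condition (SOSC) hold at every global minimizer \cite{N14}, but it is not finite in general \cite{S00}.

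Sharper estimates are available on special sets. On the sphere, the rate $O(r^{-1})$ follows from the work of Reznick \cite{R95}, and Fang and Fawzi \cite{FF21} improved it to $O(r^{-2})$. Their kernel method also gives $O(r^{-2})$ on the ball and, for the Schm\"udgen-type hierarchy, on the simplex and the hypercube \cite{LS23,S22}. For the hierarchy $f_r$ on the hypercube, Baldi and Slot \cite{BS24} proved the upper bound $O(r^{-1})$ and the lower bound $\Omega(r^{-8})$. The true exponents were left open in these works; see the survey \cite{LS24}. Apart from low-dimensional cases of finite convergence, we know of no earlier bound on these sets that holds for all objectives and has an exponent larger than two.

We show that the true exponent is four. Our proof uses local models like those of Zhou, Ding and Zhang \cite{ZDZ}. They replace a problem on a manifold, near a point $\bar x$, by its pullback to the tangent space under a retraction $R_{\bar x}$. They then apply Euclidean theory to this local model and check that the resulting conditions do not depend on the retraction. Their subjects are perturbation analysis and the local convergence of algorithms. The obstacle to using such models for the SOS hierarchy is that retractions are not polynomial, so they do not transport algebraic certificates. We remove this obstacle by proving the Euclidean estimate for all \emph{smooth} nonnegative functions. Local models can then be glued by a partition of unity, and so can the augmented Lagrangian models provided by variational sufficiency \cite{R23,ZDZ}.

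The Euclidean estimate has two parts. First, a smooth nonnegative function on a box is within $O(n^{-4})$, uniformly, of a Putinar certificate of degree $O(n)$. This rests on the decomposition of Fefferman and Phong \cite{FP78}, followed by a step that eliminates products of constraints. Second, a polynomial remainder of degree $n$ can be absorbed in degree $O(n)$ at the cost of a constant multiple of its uniform norm. The closest earlier argument is that of Bach and Rudi \cite{BR23}, who truncate a smooth SOS decomposition on the torus, assuming nondegenerate minimizers. Under LICQ, our result assumes nothing about the objective.

Section~\ref{sec:pre} collects notation and classical facts. Section~\ref{sec:box} proves the two estimates on the box. In Section~\ref{sec:rate} we build the local models and derive the upper and lower bounds. Sections~\ref{sec:app1} and~\ref{sec:app2} apply them to the standard feasible sets, and Section~\ref{sec:con} lists the remaining questions.

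\section{Preliminaries and notations}\label{sec:pre}
Smooth means $C^\infty$. For a map $b$ with values in a Euclidean space, $\|b^{(j)}(x)\|$ is the operator norm of its $j$th derivative. We write $\|b\|_X$ for the uniform norm on $X$, and $\|b\|_{C^k(X)}:=\max_{j\le k}\|b^{(j)}\|_X$. The letter $C$ denotes a positive constant that may change from line to line.

Let $\B:=[-1,1]^D$ and $w_j(z):=1-z_j^2$. Let $\mathcal P_n$ be the space of polynomials of degree at most $n$ \emph{in each variable}. We put
\[
\mathcal C_n:=\Big\{\sigma_0+\sum_{j=1}^Dw_j\sigma_j\ \Big|\ \text{the $\sigma_j$ are SOS and each summand lies in }\mathcal P_{2n}\Big\}.
\]
For $D=1$, the Markov--Luk\'acs theorem says that $\mathcal C_n$ contains every element of $\mathcal P_{2n}$ that is nonnegative on $[-1,1]$. We also use two standard facts; see \cite{M08}. The sums of squares of elements of a finite-dimensional space of polynomials form a closed convex cone. Since $\Q$ is Archimedean, every polynomial $p$ satisfies $\Lambda-p\in\Q$ for all large $\Lambda$.

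Let $\T^D:=(\R/2\pi\mathbb Z)^D$ and $\cos\theta:=(\cos\theta_1,\dots,\cos\theta_D)$. A trigonometric polynomial that is even in each variable is a polynomial in $\cos\theta$. If it is odd in $\theta_j$ and even in the other variables, it is $\sin\theta_j$ times such a polynomial.

Fix a real even Schwartz function $\omega$ on $\R$ whose Fourier transform is supported in $[-1,1]$ and equals one near zero. For a smooth map $b$ on $\T^D$, define
\[
J_nb(\theta):=\int_{\R^D}b(\theta-y/n)\,\omega(y_1)\cdots\omega(y_D)\,dy .
\]
This is a trigonometric polynomial of degree at most $n$ in each variable, and $J_n$ preserves parity in each variable. The kernel has integral one, and all its other moments vanish. Taylor's formula therefore gives
\begin{equation}\label{eq:jackson}
\|b-J_nb\|_{\T^D}\le Cn^{-j}\|b^{(j)}\|_{\T^D},\qquad j=2,4.
\end{equation}
Here $C$ depends only on $D$, and not on the dimension of the target space.

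LICQ holds at $\bar x\in S$ if the gradients at $\bar x$ of all $h_j$ and of the active $g_i$ are linearly independent. A \emph{retraction} at a point $\bar x$ of a submanifold $\M$ is a smooth map $R_{\bar x}$ from a neighborhood of zero in $T_{\bar x}\M$ to $\M$ with $R_{\bar x}(\xi)=\bar x+\xi+O(\|\xi\|^2)$.

The lower bounds will be proved at points of the following kind.

\begin{definition}\label{def:free}
A point $\bar x\in S$ is \emph{free} if one of the following holds:
\begin{itemize}
\item[(a)] there are no equality constraints and $g(\bar x)>0$;
\item[(b)] $\M$ is compact, and $h'(x)$ is surjective and $g(x)>0$ for all $x\in\M$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:bern}
Let $\bar x$ be free and let $R_{\bar x}$ be a retraction. There are a constant $C$ and a compact neighborhood $\mathcal K$ of $\bar x$ in $\M$, with $g>0$ on $\mathcal K$, such that
\[
\|(P\circ R_{\bar x})^{(j)}(\xi)\|\le Cn^j\|P\|_{\mathcal K},\qquad 0\le j\le3,\quad\|\xi\|\le1/C,
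\]
for every $n\ge1$ and every vector-valued polynomial $P$ of degree at most $n$.
\end{lemma}
\begin{proof}
By taking inner products with unit vectors, we may assume that $P$ is scalar. In case (a), let $\mathcal K$ be a small cube centered at $\bar x$. Apply Bernstein's interior inequality on three nested cubes, and then the chain rule.

In case (b), let $\mathcal K=\M$. Bos, Levenberg, Milman and Taylor \cite{BLMT95} proved that on a smooth compact algebraic submanifold without boundary, the derivative of a polynomial $P$ in any unit tangent direction is at most $C(\deg P)\|P\|_{\M}$ in absolute value. (On a sphere, this is Bernstein's inequality along great circles.) The columns of
\[
\det(h'h'^{\top})\,I-h'^{\top}\operatorname{adj}(h'h'^{\top})\,h'
\]
are polynomial vector fields that span the tangent spaces of $\M$. Each of them raises degrees by a bounded amount, so the inequality can be iterated three times. Near $\bar x$, the coordinate fields of the chart $R_{\bar x}$ are smooth combinations of these fields. \qed
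\end{proof}

\section{Approximation properties of certificates on a box}\label{sec:box}
In this section, all constants depend only on $D$. We first show how to certify a uniform bound on a polynomial. We then approximate smooth nonnegative functions by elements of $\mathcal C_n$.

\subsection{Certificates for bounded polynomials}
The point of the next result is that its constant does not depend on $n$.

\begin{proposition}\label{pro:absorb}
If $n\ge1$ and $p\in\mathcal P_n$, then $9^D\|p\|_{\B}+p\in\mathcal C_{3n}$.
\end{proposition}
\begin{proof}
We may assume that $\|p\|_\B=1$. Let $\mu$ be the Chebyshev probability measure on $[-1,1]$, and let $T_j$ be the Chebyshev polynomials. The kernel $k(x,y):=1+2\sum_{j=1}^{3n}T_j(x)T_j(y)$ reproduces polynomials of degree at most $3n$ in $L^2(\mu)$. Let
\begin{equation}\label{eq:dirichlet}
G_n(\theta):=\frac1{2n+1}\sum_{|j|\le n}e^{\mathrm ij\theta}.
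\end{equation}
This function is real and even, satisfies $|G_n|\le G_n(0)=1$, and has mean square $1/(2n+1)$. Define $\kappa$ by
\[
\kappa(\cos\varphi,\cos\theta):=G_n(\theta-\varphi)+G_n(\theta+\varphi)-G_n(\theta-\varphi)G_n(\theta+\varphi).
\]
The right side is even in $\theta$ and in $\varphi$, so $\kappa$ is a polynomial of degree at most $2n$ in each variable. Moreover, $\kappa(x,x)=1$ and $|\kappa|\le2|G_n(\theta-\varphi)|+|G_n(\theta+\varphi)|$. It follows that the univariate SOS polynomials
\[
A(x):=(2n+1)\int\kappa(x,y)^2d\mu(y),\qquad
B(x):=\frac1{2n+1}\int k(x,y)^2d\mu(y)
\]
satisfy $A\le9$ and $B=k(x,x)/(2n+1)\le3$ on $[-1,1]$. Their degrees are at most $6n$.

Put $\phi(z,y):=\prod_j\sqrt{2n+1}\,\kappa(z_j,y_j)$ and $\psi(z,y):=\prod_j k(z_j,y_j)/\sqrt{2n+1}$. For fixed $z$, the polynomial $y\mapsto p(y)\prod_j\kappa(z_j,y_j)$ lies in $\mathcal P_{3n}$ and takes the value $p(z)$ at $y=z$. Hence $p(z)=\int p(y)\phi\psi\,d\mu^D(y)$, and
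\begin{multline*}
p(z)+\frac12\prod_jA(z_j)+\frac12\prod_jB(z_j)\\
=\int\Big[\frac{1+p(y)}4(\phi+\psi)^2+\frac{1-p(y)}4(\phi-\psi)^2\Big]d\mu^D(y).
\end{multline*}
The right side is a sum of squares of elements of $\mathcal P_{3n}$. Finally,
\[
9^D-\prod_jA(z_j)=\sum_{j=1}^D9^{D-j}\big(9-A(z_j)\big)\prod_{i<j}A(z_i)\in\mathcal C_{3n}
\]
by the Markov--Luk\'acs theorem, and the same holds for $B$. Adding half of each of these two polynomials to the previous identity proves the claim. \qed
\end{proof}

\subsection{Decompositions of smooth nonnegative functions}
We will write a function as a sum of squares of pieces that each live at a single scale.

\begin{definition}\label{def:adm}
A family $(b_\nu)$ of smooth real functions on $\R^D$ or $\T^D$ is \emph{$C$-admissible} if its supports are locally finite, each point lies in at most $C$ of them, and each $b_\nu$ has a \emph{scale} $\delta_\nu\in(0,1]$ with
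\[
\|b_\nu^{(j)}\|\le C\delta_\nu^{\,2-j}\quad\text{everywhere},\qquad 0\le j\le4.
\]
\end{definition}

The next lemma is a form of the Fefferman--Phong decomposition \cite{FP78}; see \cite{B05,LM07} for refinements. We include their argument because we need the bounds on the individual pieces.

\begin{lemma}\label{lem:FP}
Let $u>0$ be smooth on $\R^D$, with $\|u\|_{C^6(\R^D)}\le1$. Then $u=\sum_\nu b_\nu^2$ for a $C$-admissible family whose supports have diameter at most one.
\end{lemma}
\begin{proof}
We use induction on $D$. For $D=0$, take $b=\sqrt u$ with scale one. Let $D\ge1$.

\emph{Step 1: rescaling.} Put $\delta(x):=\max\{u(x)^{1/4},\|u''(x)\|^{1/2}\}\in(0,1]$. Fix $x$ and let $v(y):=\delta(x)^{-4}u(x+\delta(x)y)$. Then $\max\{v(0),\|v''(0)\|\}=1$, and $\|v^{(j)}\|\le1$ everywhere for $j=4,5,6$. Since $v(\pm y)>0$, Taylor's formula gives
\begin{equation}\label{eq:odd}
\Big|v'(0)y+\frac16v'''(0)y^3\Big|\le v(0)+\frac12v''(0)y^2+\frac1{24}\|y\|^4 .
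\end{equation}
Taking $y=e$ and $y=2e$ for unit vectors $e$ bounds $v'(0)$ and $v'''(0)$ by absolute constants. Hence there is an absolute constant $K\ge1$ such that $\|v^{(j)}(y)\|\le K$ for $\|y\|\le1$ and $j\le6$. In particular, $\max\{v(y),\|v''(y)\|\}\in[\frac12,\frac32]$ for $\|y\|\le1/(2K)$. Therefore
\begin{equation}\label{eq:slow}
\tfrac12\delta(x)\le\delta(x')\le2\delta(x)\qquad\text{if }\|x'-x\|\le\delta(x)/(2K).
\end{equation}

\emph{Step 2: local decomposition.} Set
\[
a_1:=\frac1{4K},\qquad a_2:=\frac{a_1}{8K},\qquad\tau:=\frac{a_2^2}4,\qquad\eta:=\frac\tau{2K}.
\]
We claim that $v=\sum_\lambda\beta_\lambda^2$ on the ball $\|y\|<\eta$, for a family that satisfies the conditions of Definition~\ref{def:adm} on this ball. If $v(0)\ge\tau$, then $v\ge\tau/2$ on the ball, and we take the single function $\sqrt v$ with scale one.

Suppose that $v(0)<\tau$. Then $\|v''(0)\|=1$. By \eqref{eq:odd}, every eigenvalue of $v''(0)$ is at least $-2\tau-\frac1{12}>-1$. After a rotation we thus have $\partial_1^2v(0)=1$. Write $y=(y_1,y')$. On the cylinder $|y_1|\le a_1$, $\|y'\|\le a_2$, we have $\partial_1^2v\ge\frac12$. The inequalities $v(\pm\sqrt\tau,0)>0$ give $|\partial_1v(0)|\le2K\sqrt\tau=a_1/8$, and hence $|\partial_1v(0,y')|\le a_1/4$.

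It follows that $\partial_1v(\cdot,y')$ has a unique zero $X(y')$ in $[-a_1,a_1]$, and $|X(y')|\le a_1/2$. By the implicit function theorem, $X$ is smooth with $C^5$ norm at most $C$. On the cylinder,
\[
v(y)=v_1(y')+(y_1-X(y'))^2H(y),
\]
where $v_1(y'):=v(X(y'),y')>0$ and
\[
H(y):=\int_0^1(1-s)\,\partial_1^2v\big(X(y')+s(y_1-X(y')),y'\big)\,ds\ge\frac14 .
\]
The function $(y_1-X)\sqrt H$ has $C^4$ norm at most $C$, and we give it scale one. Since $\nabla v_1(y')=(\nabla_{y'}v)(X(y'),y')$, the function $v_1$ has $C^6$ norm at most $C$.

Let $0\le\zeta\le1$ be a fixed cutoff that is supported in $\|y'\|<a_2$ and equals one on $\|y'\|\le a_2/2$. The induction hypothesis applies to a fixed multiple of the positive function $\zeta v_1+1-\zeta$ on $\R^{D-1}$. Since $\eta\le a_2/2$, the claim follows.

\emph{Step 3: gluing.} Choose a maximal disjoint family of balls with centers $x_i$ and radii $\eta\delta_i/8$, where $\delta_i:=\delta(x_i)$. By maximality and \eqref{eq:slow}, the concentric balls of radii $\eta\delta_i/2$ cover $\R^D$. By \eqref{eq:slow} and a volume count, those of radii $\eta\delta_i$ are locally finite and have bounded overlap, and intersecting ones have comparable radii. Normalizing bump functions on the latter balls gives functions $\chi_i$ supported in them, with $\sum_i\chi_i^2=1$ and $\|\chi_i^{(j)}\|\le C\delta_i^{-j}$ for $j\le4$.

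Let $\beta_{i\lambda}$, with scales $\delta_{i\lambda}$, be the functions of Step 2 at $x_i$. Put
\[
b_{i\lambda}(x):=\delta_i^2\,\chi_i(x)\,\beta_{i\lambda}\big((x-x_i)/\delta_i\big).
\]
Then $u=\sum b_{i\lambda}^2$. By the Leibniz rule, this family is $C$-admissible with scales $\delta_i\delta_{i\lambda}$. \qed
\end{proof}

Under the substitution $z=\cos\theta$, a square that comes from a function odd in several variables produces a product of several $w_j$. Such products are not allowed in $\mathcal C_n$. The next lemma removes them.

\begin{lemma}\label{lem:parity}
Let $U>0$ be smooth on $\T^D$ and even in each variable, with $\|U\|_{C^6(\T^D)}\le1$. For every $n\ge1$ there is a finite $C$-admissible family on $\T^D$ such that
\[
\Big\|U-\sum_\nu b_\nu^2\Big\|_{\T^D}\le Cn^{-4},
\]
and each $b_\nu$ is odd in at most one variable and even in all the others.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:FP} to $U$ as a function on $\R^D$. Multiply the pieces by a fixed smooth compactly supported function $\chi$ with $\sum_{k\in\mathbb Z^D}\chi(\cdot+2\pi k)^2=1$, and periodize them. Since the supports have diameter at most one, periodization commutes with squaring. We obtain a finite $C$-admissible family on $\T^D$ whose squares sum to $U$.

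Split each member $b$ into its components $b_I$, $I\subseteq\{1,\dots,D\}$, where $b_I$ is odd in the variables in $I$ and even in the others. By orthogonality of characters,
\[
\sum_Ib_I(\theta)^2=2^{-D}\sum_{\epsilon\in\{\pm1\}^D}b(\epsilon_1\theta_1,\dots,\epsilon_D\theta_D)^2.
\]
Since $U$ is even in each variable, the components again form a $C$-admissible family whose squares sum to $U$.

Now let $b$ be a member, of scale $\delta$, that is odd in two variables, say $\theta_1$ and $\theta_2$. Put $s:=(\sin^2\theta_1+\sin^2\theta_2)^{1/2}$. The function $b$ vanishes where $\sin\theta_1=0$ and where $\sin\theta_2=0$. Thus $b$ and $b'$ vanish on $\{s=0\}$. As $\|b''\|\le C$, we get
\begin{equation}\label{eq:vanish}
|b|\le Cs^2,\qquad\|b'\|\le Cs.
\end{equation}
Fix a smooth function $\zeta$ supported in $[\frac12,2]$ with $\sum_{l\in\mathbb Z}\zeta(2^ls)^2=1$ for $s>0$. Replace $b$ by the functions
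\[
b_{l,i}:=\zeta(2^ls)\,\frac{\sin\theta_i}{s}\,b,\qquad i=1,2,\quad l\ge-1,\quad 2^l\le n.
\]
Each $b_{l,i}$ is even in $\theta_i$, and its other parities are those of $b$. The sum $\sum b_{l,i}^2$ lies between $0$ and $b^2$, and it equals $b^2$ where $s\ge2/n$. By \eqref{eq:vanish}, the loss is at most $Cn^{-4}$, and it is supported in the support of $b$.

The $j$th derivative of the factor in front of $b$ is bounded by $C2^{lj}$. Put $\delta':=\min\{\delta,2^{-l}\}$. On the support of this factor we have $\|b^{(j)}\|\le C\delta'^{\,2-j}$ for all $j\le4$. For $j\le1$ this uses \eqref{eq:vanish}, and for $j\ge2$ it follows from $\delta'\le\delta$. Hence $b_{l,i}$ satisfies the bounds of Definition~\ref{def:adm} with scale $\delta'$. Each point lies in at most six of the new supports.

Apply this replacement simultaneously to all members that are odd in at least two variables. By bounded overlap, the total loss is at most $Cn^{-4}$. After at most $D-1$ rounds the family has the required parities. \qed
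\end{proof}

\begin{theorem}\label{thm:box}
Let $u$ be smooth near $\B$ and nonnegative on $\B$. For every $n\ge1$ there is $\sigma\in\mathcal C_n$ with
\[
\|u-\sigma\|_\B\le Cn^{-4}\|u\|_{C^6(\B)} .
\]
\end{theorem}
\begin{proof}
By homogeneity, we may assume that $u(\cos\theta)$ has $C^6$ norm $\frac12$. Apply Lemma~\ref{lem:parity} to $U(\theta):=u(\cos\theta)+\frac12n^{-4}$. Put $p_\nu:=J_nb_\nu$ and $e_\nu:=b_\nu-p_\nu$. Then
\[
\Big|\sum_\nu p_\nu^2-\sum_\nu b_\nu^2\Big|\le2\sum_\nu|b_\nu||e_\nu|+\sum_\nu e_\nu^2 .
\]
By \eqref{eq:jackson} with $j=4$, we have $|b_\nu||e_\nu|\le C\delta_\nu^2\cdot n^{-4}\delta_\nu^{-2}=Cn^{-4}$. At each point at most $C$ of these products are nonzero. For the second sum, apply \eqref{eq:jackson} with $j=2$ to the vector-valued map $(b_\nu)_\nu$. Its second derivative is at most $C$ by bounded overlap, so $\sum_\nu e_\nu^2\le Cn^{-4}$.

Therefore $|u(\cos\theta)-\sum p_\nu^2|\le Cn^{-4}$. By the parities of the $p_\nu$, we have $\sum p_\nu(\theta)^2=\sigma(\cos\theta)$ for some $\sigma\in\mathcal C_n$. \qed
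\end{proof}

\section{Convergence rate of the hierarchy}\label{sec:rate}
We now return to problem \eqref{eq:P}. We first lift it to a box and construct local models there. The two subsequent subsections prove the upper and lower bounds.

\subsection{Lifted problem and its local models}
Fix $\Lambda>0$ such that $S\subset(-\Lambda,\Lambda)^N$ and all the polynomials $\Lambda^2-x_j^2$ and $\Lambda-g_i$ lie in $\Q$. As in \cite{TT25}, we introduce slack variables. Let $D:=N+m$ and
\[
z=(x,t)\in\B_\Lambda:=[-\Lambda,\Lambda]^N\times[0,\Lambda]^m,\qquad c(z):=\big(h(x),\,g(x)-t\big).
\]
Then \eqref{eq:P} amounts to minimizing $f(x)$ over $z\in\B_\Lambda$ subject to $c(z)=0$.

\begin{definition}
A \emph{smooth certificate} for $f-\gamma$ on an open set $\mathcal U\subseteq\R^D$ is a pair $(u,a)$ of smooth maps on $\mathcal U$ such that
\[
f(x)-\gamma=u(z)+\langle a(z),c(z)\rangle\quad\text{and}\quad u(z)\ge0\qquad\text{for all }z\in\mathcal U\cap\B_\Lambda.
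\]
It is \emph{global} if $\mathcal U\supseteq\B_\Lambda$.
\end{definition}

\begin{proposition}\label{pro:transfer}
There is a constant $C$, depending only on $g$, $h$ and $\Lambda$, with the following property. If $(u,a)$ is a global smooth certificate for $f-\gamma$, then
\[
f_r\ge\gamma-C\big(\|u\|_{C^6(\B_\Lambda)}+\|a\|_{C^4(\B_\Lambda)}\big)r^{-4}
\qquad\text{for all }r\ge C\max\{1,\deg f\}.
\]
\end{proposition}
\begin{proof}
Identify $\B_\Lambda$ with $\B$ by an affine change of each variable. Let $n\ge\max\{1,\deg f,\deg c\}$. Theorem~\ref{thm:box} gives an approximation $\sigma\in\mathcal C_n$ of $u$. Estimate \eqref{eq:jackson}, applied to $a(\cos\theta)$, gives an approximation $a_n$ of $a$ with components in $\mathcal P_n$. The polynomial
\[
E:=f-\gamma-\sigma-\langle a_n,c\rangle\in\mathcal P_{2n}
\]
equals $u-\sigma+\langle a-a_n,c\rangle$ on the box. Thus $\varepsilon:=9^D\|E\|_{\B_\Lambda}\le C(\|u\|_{C^6}+\|a\|_{C^4})n^{-4}$. By Proposition~\ref{pro:absorb},
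\[
f-\gamma+\varepsilon-\langle a_n,c\rangle=\sigma+(\varepsilon+E)\in\mathcal C_{6n}.
\]

Substitute $t=g(x)$ in this polynomial identity. The term $\langle a_n,c\rangle$ becomes a combination of the $h_j$ of degree $O(n)$. The generators $w_j$ become positive multiples of $\Lambda^2-x_j^2$ and of
\[
g_i(\Lambda-g_i)=\Lambda^{-1}\big[(\Lambda-g_i)^2g_i+g_i^2(\Lambda-g_i)\big].
\]
These are fixed elements of $\Q$. Hence $f-\gamma+\varepsilon\in\Q_{C_1n}$ for an integer $C_1$ that depends only on $g$, $h$ and $\Lambda$. Take $n=\lfloor r/C_1\rfloor$. \qed
\end{proof}

Smooth certificates have two local sources. The first is the tangent-space model of the lifted problem.

\begin{lemma}\label{lem:licq}
If LICQ holds at $\bar x\in S$, then $f-f^*$ has a smooth certificate near $\bar z:=(\bar x,g(\bar x))$. The neighborhood does not depend on $f$. On it, $\|u\|_{C^6}+\|a\|_{C^4}\le C\|f\|_{C^6([-\Lambda,\Lambda]^N)}$, with $C$ independent of $f$.
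\end{lemma}
\begin{proof}
Let $I$ be the active set, and let $\Pi$ be the orthogonal projection onto $T:=\ker h'(\bar x)\cap\ker g_I'(\bar x)$. Define
\[
\xi(z):=\big(t_I,\Pi(x-\bar x)\big)\in\R^I\times T,\qquad\Psi(z):=\big(c(z),\xi(z)\big).
\]
If $\Psi'(\bar z)(\dot x,\dot t)=0$, then $\dot x\in T$ and $\Pi\dot x=0$, so $\dot x=0$ and $\dot t=0$. By LICQ, the target space of $\Psi$ has dimension $D$. Hence $\Psi$ maps a neighborhood of $\bar z$ diffeomorphically onto a ball centered at zero.

The linear part of $\xi(\cdot)$ identifies the tangent space of the manifold $\{c=0\}$ at $\bar z$ with $\R^I\times T$. Under this identification, $R_{\bar z}(\xi):=\Psi^{-1}(0,\xi)$ is a retraction that preserves the coordinates $t_I$. Shrink the ball so that $\Psi$ and $\Psi^{-1}$ have bounded derivatives up to order six, and so that $x\in(-\Lambda,\Lambda)^N$ and $t_i>0$, $i\notin I$, on the neighborhood. Then the $x$-component of $R_{\bar z}(\xi(z))$ is feasible whenever $t_I\ge0$.

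Regard $f$ as a function of $z$, and let $F:=f\circ\Psi^{-1}$. With $\nabla_1$ denoting the gradient in the first block, put
\[
u(z):=f\big(R_{\bar z}(\xi(z))\big)-f^*,\qquad a(z):=\int_0^1\nabla_1F\big(s\,c(z),\xi(z)\big)\,ds .
\]
Then $f-f^*=u+\langle a,c\rangle$, and $u\ge0$ on the box. The norm bound follows from the chain rule. \qed
\end{proof}

The second source needs no constraint qualification.

\begin{definition}\label{def:aug}
A point $\bar x\in S$ has an \emph{augmented multiplier} if there are $y\in\R^{\ell+m}$ and $\rho\ge0$ such that
\begin{equation}\label{eq:aug}
f(x)+\langle y,c(z)\rangle+\frac\rho2\|c(z)\|^2\ge f(\bar x)
\end{equation}
for all $z=(x,t)$ near $\bar z=(\bar x,g(\bar x))$ with $t\ge0$.
\end{definition}

\begin{remark}\label{rm:aug}
The infimum of the left side of \eqref{eq:aug} over $t\ge0$ is the augmented Lagrangian. Under variational sufficiency, a Karush--Kuhn--Tucker (KKT) pair is a local saddle point of this function; see \cite[Theorem 1]{R23} and \cite[Section 4]{ZDZ}. Thus variational sufficiency implies \eqref{eq:aug}.

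It is classical that SOSC at a KKT pair does so too. Write the multiplier as $y=(y_h,-\lambda)$ with $\lambda\ge0$. Then $f+\langle y,c\rangle=L(x)+\langle\lambda,t\rangle$, where $L$ is the Lagrangian. Suppose that \eqref{eq:aug} fails with $\rho=k$ at points $z_k\to\bar z$, and put $s_k:=\|z_k-\bar z\|$. Since $L(x_k)-f(\bar x)=O(s_k^2)$, we get $c(z_k)=o(s_k)$, $\langle\lambda,t_k\rangle=O(s_k^2)$ and $L(x_k)<f(\bar x)$. Every limit point of $(x_k-\bar x)/s_k$ is then a nonzero critical direction on which $L''(\bar x)$ is nonpositive. This contradicts SOSC.
\end{remark}

\subsection{Upper bounds}
\begin{theorem}\label{thm:upper}
The following statements hold for problem \eqref{eq:P}.
\begin{itemize}
\item[\rm(i)] If each global minimizer satisfies LICQ or has an augmented multiplier, then $f^*-f_r=O(r^{-4})$.
\item[\rm(ii)] If LICQ holds at every point of $S$, then there is a constant $C$, independent of $f$, such that
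\[
f^*-f_r\le C\|f\|_{C^6([-\Lambda,\Lambda]^N)}\,r^{-4}\qquad\text{for all }r\ge C\max\{1,\deg f\}.
\]
\end{itemize}
\end{theorem}
\begin{proof}
We construct a smooth certificate for $f-f^*$ near each point $\bar z=(\bar x,\bar t)\in\B_\Lambda$. If $c(\bar z)\ne0$, take $u=0$ and $a=(f-f^*)c/\|c\|^2$. Otherwise $\bar x\in S$ and $\bar t=g(\bar x)$, and at least one of three cases applies.
\begin{itemize}
\item If $f(\bar x)>f^*$, take $u=f-f^*$ and $a=0$.
\item If LICQ holds at $\bar x$, use Lemma~\ref{lem:licq}.
\item If $\bar x$ is a global minimizer satisfying \eqref{eq:aug}, take $u=f-f^*+\langle y,c\rangle+\frac\rho2\|c\|^2$ and $a=-y-\frac\rho2c$.
\end{itemize}
Choose a finite subcover of $\B_\Lambda$, with certificates $(u_i,a_i)$, and a subordinate smooth partition of unity $(\chi_i)$. Then $(\sum\chi_iu_i,\sum\chi_ia_i)$ is a global smooth certificate. Proposition~\ref{pro:transfer} proves (i).

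For (ii), use Lemma~\ref{lem:licq} at every point with $c(\bar z)=0$. The cover and the partition of unity are then independent of $f$, and the norms of the global certificate are at most $C\|f\|_{C^6([-\Lambda,\Lambda]^N)}$. \qed
\end{proof}

By the \L ojasiewicz inequality, every system of constraints admits an exponent $\alpha\in(0,1]$ such that
\begin{equation}\label{eq:loj}
\operatorname{dist}(x,S)\le C\big\|\big(h(x),\min\{g(x),0\}\big)\big\|^{\alpha}\qquad\text{for all }x\in[-\Lambda,\Lambda]^N.
\end{equation}
One can take $\alpha=1$ if the Mangasarian--Fromovitz constraint qualification holds on $S$.

\begin{corollary}\label{cor:loj}
If \eqref{eq:loj} holds, then $f^*-f_r=O(r^{-2\alpha})$ for every polynomial $f$.
\end{corollary}
\begin{proof}
Since $f$ is Lipschitz on $[-\Lambda,\Lambda]^N$, there is $K$ such that $f-f^*\ge-K\|c\|^\alpha$ on $\B_\Lambda$. Distinguishing the cases $\|c\|\le r^{-2}$ and $\|c\|>r^{-2}$ gives $\|c\|^\alpha\le r^{-2\alpha}+r^{4-2\alpha}\|c\|^2$. Put $\gamma:=f^*-Kr^{-2\alpha}$. Then
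\[
u:=f-\gamma+Kr^{4-2\alpha}\|c\|^2,\qquad a:=-Kr^{4-2\alpha}c
\]
is a global smooth certificate for $f-\gamma$ with norms $O(r^{4-2\alpha})$. Apply Proposition~\ref{pro:transfer}. \qed
\end{proof}

\subsection{Lower bounds}
Suppose that the local model at a free global minimizer $\bar x$ has the expansion
\begin{equation}\label{eq:quartic}
f(R_{\bar x}(\xi))=f^*+q(\xi)+O(\|\xi\|^5),
\end{equation}
where $q$ is a quartic form on $T_{\bar x}\M$. Two retractions differ by a change of variables $\xi\mapsto\xi+O(\|\xi\|^2)$, so $q$ does not depend on the retraction. A leading form that is not SOS is a well-known obstruction to exact representations, both algebraic \cite{S00} and smooth \cite{BBCP06}. We make it quantitative by magnifying the model by the factor $r$. Polynomial inequalities were used for lower bounds earlier, by Stengle \cite{S96} and in \cite{BS24}.

\begin{lemma}\label{lem:limit}
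Let $q$ be a nonnegative quartic form on $\R^d$, and let $\mathcal V$ be a linear space of polynomials of degree at most two. Let $V_r$ be a sequence of maps from the unit ball to Euclidean spaces, with uniformly bounded $C^3$ norms. Assume that the second-order Taylor polynomial at zero of every component of $V_r$ lies in $\mathcal V$. Assume also that, uniformly on the ball,
\[
\|V_r(y)\|^2=\lambda_r(y)^2q(y)+o(1),\qquad\text{where }|\lambda_r(y)-1|\le C\|y\|.
\]
Then $q$ is a sum of squares of elements of $\mathcal V$.
\end{lemma}
\begin{proof}
Let $W_r$ be the second-order Taylor polynomial of $V_r$, so that $\|V_r-W_r\|\le C\|y\|^3$. The polynomials $\|W_r\|^2$ are sums of squares of elements of $\mathcal V$, and they are uniformly bounded on the ball. A subsequence therefore converges to such a sum $\sigma$. In the limit, $|\sqrt\sigma-\sqrt q|\le C\|y\|^3$. Hence $\sqrt\sigma=O(\|y\|^2)$ and $\sigma-q=O(\|y\|^5)$. Both polynomials have degree at most four, so $\sigma=q$. \qed
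\end{proof}

\begin{theorem}\label{thm:lower}
Let $\bar x$ be a free global minimizer at which \eqref{eq:quartic} holds with a form $q$ that is not SOS. Then there is $c_0>0$ such that
\[
f^*-f_r\ge c_0r^{-4}\qquad\text{for all }r\ge1.
\]
For every free point $\bar x$ with $\dim T_{\bar x}\M\ge4$, some quartic polynomial $f$ satisfies these hypotheses.
\end{theorem}
\begin{proof}
Put $\varepsilon_r:=f^*-f_r+r^{-5}$, and suppose that the bound fails. Since $f_r$ is nondecreasing, $r^4\varepsilon_r\to0$ along some sequence $r\to\infty$. We consider only large $r$ in this sequence. As $f-f^*+\varepsilon_r\in\Q_r$, there are vector-valued polynomials $P_i$ of degree at most $r$ with
\[
f-f^*+\varepsilon_r=\sum_{i=0}^mg_i\|P_i\|^2\quad\text{on }\M,\qquad g_0:=1 .
\]
Let $\mathcal K$ be as in Lemma~\ref{lem:bern}. By \eqref{eq:quartic} and compactness, $f-f^*\le C\|x-\bar x\|^4$ on $\mathcal K$. The $g_i$ have a positive lower bound there, so
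\[
\|P_i(x)\|\le C\big(\|x-\bar x\|^2+r^{-2}\big)\qquad\text{for }x\in\mathcal K .
\]

With $s:=\|x-\bar x\|/\operatorname{diam}\mathcal K$, define
\[
k_r(x):=\Big(\frac{T_{2r+1}(s)}{(2r+1)s}\Big)^2 .
\]
This is a polynomial in $x$ of degree $4r$. It satisfies $k_r(\bar x)=1$ and $0\le k_r\le\min\{1,(rs)^{-2}\}$ on $\mathcal K$. Hence $\|k_rP_i\|_{\mathcal K}\le Cr^{-2}$. On the unit ball of $T_{\bar x}\M$, put
\[
V_r(y):=r^2\big(\sqrt{g_i}\,k_rP_i\big)_{i=0}^m\big(R_{\bar x}(y/r)\big),\qquad\lambda_r(y):=k_r\big(R_{\bar x}(y/r)\big).
\]
By Lemma~\ref{lem:bern}, the $V_r$ have uniformly bounded $C^3$ norms, and $|\lambda_r(y)-1|\le C\|y\|$. Moreover,
\[
\|V_r(y)\|^2=\lambda_r(y)^2\,r^4\big(f(R_{\bar x}(y/r))-f^*+\varepsilon_r\big)=\lambda_r(y)^2q(y)+o(1).
\]
Lemma~\ref{lem:limit}, with $\mathcal V$ the space of all polynomials of degree at most two, shows that $q$ is SOS. This is a contradiction.

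For the last statement, recall that the Choi--Lam form
\[
q_0(y):=y_1^2y_2^2+y_2^2y_3^2+y_3^2y_1^2+y_4^4-4y_1y_2y_3y_4
\]
is nonnegative and not SOS \cite{CL77}. Choose orthonormal vectors $e_1,\dots,e_4\in T_{\bar x}\M$, and take $f(x):=q_0(\langle e_1,x-\bar x\rangle,\dots,\langle e_4,x-\bar x\rangle)$. \qed
\end{proof}

\begin{remark}\label{rm:schm}
Theorems~\ref{thm:upper} and~\ref{thm:lower} also hold for the Schm\"udgen-type hierarchy. Its values lie between $f_r$ and $f^*$, which gives the upper bound. A free point remains free when products of the $g_i$ are added to the constraints, which gives the lower bound. Thus, for a regular problem with a free point of dimension at least four, the products do not improve the worst-case exponent.
\end{remark}

\section{Application I: spheres and Stiefel manifolds}\label{sec:app1}
We say that the hierarchy has \emph{exact order four} on $S$ if $f^*-f_r=O(r^{-4})$ for every polynomial $f$, and $f^*-f_r=\Theta(r^{-4})$ for some quartic $f$. Theorems~\ref{thm:upper} and~\ref{thm:lower} give the following result.

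\begin{corollary}\label{cor:manifold}
Let $S=\M$ be compact, of dimension at least four, and defined by equations $h=0$ with $h'$ surjective on $\M$. Then the hierarchy has exact order four on $\M$. This applies to the unit sphere in $\R^N$ for $N\ge5$, and to every Stiefel manifold of dimension at least four.
\end{corollary}

On the sphere, this also determines the optimal exponent in Reznick's theorem on uniform denominators. In the notation below, the bounds of \cite{R95} and \cite{FF21} have orders $\epsilon^{-1}$ and $\epsilon^{-1/2}$, respectively.

\begin{corollary}\label{cor:reznick}
Let $f$ be a positive definite form of degree $2d$ on $\R^N$, and let $\epsilon$ be the ratio of its minimum to its maximum on the unit sphere. Then $\|x\|^{2k}f$ is SOS for every integer $k\ge C(N,d)\,\epsilon^{-1/4}$. For $N\ge5$ and $d=2$, the exponent $1/4$ cannot be lowered.
\end{corollary}
\begin{proof}
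All norms on the space of forms of degree $2d$ are equivalent. Theorem~\ref{thm:upper}(ii) thus gives $f_r>0$ for $r=k+d$, so $f=\sum p_\nu^2$ on the sphere with $\deg p_\nu\le r$. Since $f$ is even, we may replace each $p_\nu$ by its even and odd parts. Using powers of $\|x\|^2$, homogenize each part to degree $r$ or $r-1$. In the second case, multiply its square by $\|x\|^2$. This yields an SOS form of degree $2r$ that agrees with $\|x\|^{2k}f$ on the sphere, and hence everywhere.

For sharpness, take $f=q_0(x_1,\dots,x_4)+\eta\|x\|^4$ with small $\eta>0$, so that $\epsilon$ is comparable to $\eta$. If $\|x\|^{2k}f$ is SOS, then $q_0+\eta\in\Q_{k+2}$. Theorem~\ref{thm:lower}, applied to $q_0$ at $\bar x=(0,\dots,0,1)$, gives $\eta\ge c_0(k+2)^{-4}$. \qed
\end{proof}

\section{Application II: balls, simplices and hypercubes}\label{sec:app2}
We describe the ball by $1-\|x\|^2\ge0$, the simplex by $x\ge0$ and $1-\sum x_j\ge0$, and the hypercube by $w_j(x)\ge0$ for $j=1,\dots,N$. These descriptions are Archimedean and satisfy LICQ everywhere. Their interior points are free, so the hierarchy has exact order four on all three sets when $N\ge4$.

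On the hypercube, the corners produce the same order already in dimension two. The case $\beta=0$ of the next result is the example of Baldi and Slot \cite{BS24}.

\begin{theorem}\label{thm:cube}
Let $S=[-1,1]^N$ with $N\ge2$, and let $f:=w_1w_2+\beta(w_1^2+w_2^2)$ with $0\le\beta<\frac12$. Then $f^*-f_r=\Theta(r^{-4})$. In particular, the hierarchy has exact order four on every hypercube of dimension at least two.
\end{theorem}
\begin{proof}
The upper bound follows from Theorem~\ref{thm:upper}. We have $f^*=0$. If the lower bound fails, then $f+\varepsilon_r\in\Q_r$ along a sequence $r\to\infty$ with $r^4\varepsilon_r\to0$, as in the proof of Theorem~\ref{thm:lower}.

Substitute $x=(\cos\theta_1,\cos\theta_2,0,\dots,0)$. Then $f+\varepsilon_r=\|P(\theta)\|^2$, where each component of $P$ is a trigonometric polynomial of degree at most $r$ that is even in at least one of the two variables. Also
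\[
f=q(\theta)+O(\|\theta\|^6),\qquad q(y):=y_1^2y_2^2+\beta(y_1^4+y_2^4),
\]
so $\|P(\theta)\|\le C(\|\theta\|^2+r^{-2})$ on $[-\pi,\pi]^2$.

With $G_r$ as in \eqref{eq:dirichlet}, let $k_r(\theta):=G_r(\theta_1)^2G_r(\theta_2)^2$. Then $k_r(0)=1$, and $0\le k_r\le\min\{1,C(r\|\theta\|)^{-2}\}$ on $[-\pi,\pi]^2$. Hence $\|k_rP\|_{\T^2}\le Cr^{-2}$. Put $V_r(y):=r^2(k_rP)(y/r)$ and $\lambda_r(y):=k_r(y/r)$. By Bernstein's inequality for trigonometric polynomials, these satisfy the bounds in Lemma~\ref{lem:limit}. By parity, we may take $\mathcal V=\operatorname{span}\{1,y_1,y_2,y_1^2,y_2^2\}$.

Thus $q$ is a sum of squares of elements of $\mathcal V$. Since $q$ is a quartic form, these elements have no constant or linear terms, so $q=\sum_\nu(a_\nu y_1^2+b_\nu y_2^2)^2$. Comparing coefficients gives
\[
1=2\sum_\nu a_\nu b_\nu\le\sum_\nu(a_\nu^2+b_\nu^2)=2\beta<1,
\]
which is a contradiction. \qed
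\end{proof}

\begin{remark}
Let $N=2$ and $0<\beta<\frac12$. The minimizers are then the four vertices, and each satisfies LICQ and SOSC with zero multipliers. So if strict complementarity is dropped from the finite convergence theorem of \cite{N14}, the worst-case rate becomes exactly $r^{-4}$.
\end{remark}

\section{Conclusion}\label{sec:con}
We have shown that the SOS hierarchy converges at the rate $O(r^{-4})$ whenever each global minimizer satisfies LICQ or has an augmented multiplier. The exponent is optimal on the standard feasible sets of dimension at least four, and on hypercubes of dimension at least two. Local models enter both halves of the proof. Gluing them reduces the upper bound to an approximation theorem on a box, and magnifying them exposes the quartic form responsible for the lower bound.

Some questions remain. Our constants grow quickly with the dimension, so the explicit estimates of \cite{FF21} can be better when $r$ is comparable to $N$. On three-dimensional manifolds Theorem~\ref{thm:lower} does not apply, because nonnegative ternary quartics are SOS, and we do not know the exact exponent there. We also do not know whether the exponent $2\alpha$ in Corollary~\ref{cor:loj} can be improved.

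\end{document}
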